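\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Constant Mean Curvature Surfaces in $\R^3$ with \\ Prescribed Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Delaunay ends of a complete constant mean curvature surface have zero
total force and zero total torque. We prove the converse. Any finite
collection of Delaunay ends satisfying these two conditions is, after
arbitrarily small translations, the set of ends of a connected immersed
surface. The ends may be any noncylindrical unduloids, or any nodoids up to
the first bifurcation point. In particular, the constant mean curvature
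version of Kusner's problem has a solution, in high genus, without any
smallness assumption on the weights.

The surfaces are obtained by gluing trinoids along a prestressed frame. For
this we prove that almost all of the known trinoids with nodoid ends are
nondegenerate.
\end{abstract}

\section{Introduction}

The weight vectors of the ends of a complete minimal or constant mean
curvature surface add up to zero \cite{KKS}. Rossman's paper on minimal
surfaces with dihedral symmetry \cite{Ro1} closes with the converse question:
is every balanced configuration of vectors realized by a surface? For minimal
surfaces of genus zero this is Kusner's conjecture. It was proved for almost
all data in \cite{KUY}, and coplanar data were treated in genus zero and one
in \cite{CoRo}, \cite{Maz}. For nonzero mean curvature, \cite{Ro1} points to
the work of Kapouleas.

We consider the latter case. Throughout, a \emph{CMC surface} is a complete,
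properly immersed surface in $\R^3$ with mean curvature $H=1$. There is no
scaling, so the size of the weights matters. The general constructions
\cite{Kap}, \cite{MaPa1}, \cite{BrKa}, \cite{Tra} are perturbations of
spheres or of minimal surfaces, and the weights they produce tend to zero.
Surfaces with large weights are known in special families, such as the
genus-zero surfaces with three ends \cite{GKS1}, \cite{SKKR} or with coplanar
ends \cite{GKS2}, the surfaces made from these by end-to-end gluing
\cite{Rat}, \cite{KKR}, and the nodoids with handles \cite{PaRo}. These
families obey further restrictions. For instance, the necksizes of a
triunduloid satisfy the spherical triangle inequalities.

In this paper we show that, when the genus is left free, no restriction
survives other than the conservation laws. This holds for the weights, and
also for the axes of the ends and the positions of the necks along them.

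A Delaunay end has a weight $\tau\le 1$, a unit direction $d$, and a weight
vector $f=\tau d$. It is an unduloid if $\tau>0$, a cylinder if $\tau=1$,
and a nodoid if $\tau<0$. We write $D(f,q)$ for the end that has a neck
centered at $q$, the sign of $\tau$ being understood. Put
\[ I=(-3,0)\cup(0,1). \]
The value $-3$ is the first bifurcation point of the nodoids \cite{MaPa2},
\cite{Ro2}. If $D(f_1,q_1),\dots,D(f_k,q_k)$ are the ends of a CMC surface,
then \cite{KKS}
\begin{equation}\label{bal}
\sum_j f_j=0,\qquad \sum_j q_j\times f_j=0 .
\end{equation}

\begin{theorem}\label{main}
{\sf (Prescribed Delaunay ends)}
Let $D(f_1,q_1),\dots,D(f_k,q_k)$, $k\ge2$, be Delaunay ends with weights in
$I$ that satisfy \eqref{bal}, and let $\varepsilon>0$. For every sufficiently
large integer $N$ there is a CMC surface $M$ with the following properties:
\begin{enumerate}
\item[1)] $M$ is connected and has genus $6N(k+1)-k-2$.
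\item[2)] $M$ has exactly $k$ ends.
\item[3)] The $j$-th end is exponentially asymptotic to $D(f_j,q_j+v_j)$,
where $|v_j|<\varepsilon$.
\end{enumerate}
\end{theorem}

Thus, for weights in $I$, the closure of the set of asymptotic data of CMC
surfaces is exactly the set defined by \eqref{bal}. One should not expect to
remove the translations $v_j$. The balanced data form a space of dimension
$6k-6$, while nondegenerate surfaces come in families of dimension $3k$
\cite{KMP}. The weight vectors, on the other hand, are attained exactly.

\begin{theorem}\label{kus}
{\sf (Kusner's problem for CMC surfaces)}
Let $f_1,\dots,f_k$ be nonzero vectors with sum zero and $|f_j|<1$. Then they
are the weight vectors of a connected CMC surface of finite genus with
exactly $k$ ends, all asymptotic to unduloids. If only $|f_j|<3$, the same
holds with nodoid ends.
\end{theorem}

This is Theorem \ref{main} with all $q_j=0$. No unduloid has weight greater
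than $1$, so in the first statement only the cylinder is left out.

Our building blocks are trinoids, some of which have nodoid ends. Their
existence is due to Schmitt, Kilian, Kobayashi and Rossman \cite{SKKR}. To
glue them we need the next result. For triunduloids, nondegeneracy was proved
in \cite{KKR}, \cite{GKKRS}, by a maximum principle that is not available
for nodoid ends.

\begin{theorem}\label{nondeg}
{\sf (Nondegeneracy of trinoids)}
Let $(\tau_1,\tau_2,\tau_3)$ be admissible (Definition \ref{adm}), and
suppose that it lies on none of the countably many conics \eqref{conic}.
Then the only bounded Jacobi fields on the trinoid of \cite{SKKR} with these
weights are those induced by translations.
\end{theorem}

The proof of Theorem \ref{main} can be described in mechanical terms. A long
unduloid acts as a cable and a long nodoid as a strut, as in Kapouleas's
graphs \cite{Kap}. We hang the given ends on a large rigid frame, each bar of
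which consists of $N$ thin cables and $N$ thin struts. At a node of the
frame, a chain of trinoids transfers the weight of the end to the thin tubes
a little at a time. In this way the spherical triangle inequalities are
respected at each step and leave no trace in the result. The period problem
becomes the equilibrium problem for a prestressed elastic frame
(cf.\ \cite{CoWh}). Finally, adding one period to one tube changes the
effective length of a bar by an amount that tends to zero as $N\to\infty$.
This is what allows us to place the ends where we wish. The analytic part of
the gluing is a version of the end-to-end construction of \cite{Rat},
\cite{JlPa}.

The surfaces have large genus and are not Alexandrov embedded. Theorem
\ref{main} is false for Alexandrov embedded surfaces, already for $k=2$
\cite{KKS}. We prove nothing new about the minimal case of the problem.

\section{Preliminaries}

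\subsection{Delaunay surfaces}

The Delaunay surface of weight $\tau$ has neck radius $|\rho(\tau)|$, where
\[ \rho(\tau)=\tfrac12\bigl(1-\sqrt{1-\tau}\,\bigr). \]
Its period is
\[
P(\tau)=\int_0^\pi\!\sqrt{\sin^2\psi+\tau\cos^2\psi}\,d\psi\quad(\tau>0),
\qquad
P(\tau)=\int_0^\pi\!\frac{\cos^2\psi\,d\psi}{\sqrt{\cos^2\psi-\tau}}
\quad(\tau<0).
\]
Differentiation shows that $P'>0$, and that there are constants $c,C>0$ with
\begin{equation}\label{per}
c\le P(\tau)\le C,\qquad c\le P'(\tau)\le C|\tau|^{-1/2}
\qquad(0<|\tau|<1).
\end{equation}
The \emph{period vector} of an end is $\Pi(f)=P(\tau)d$. The ends $D(f,q)$
and $D(f,q+\Pi(f))$ agree outside a compact set, and we identify them.

In conformal coordinates the metric is $r^2(dt^2+d\theta^2)$, where $r$ is
the distance to the axis and $r_t^2=r^2-(r^2+\tau/4)^2$. The Jacobi equation
is
\[ u_{tt}+u_{\theta\theta}+\bigl(2r^2+\tau^2/(8r^2)\bigr)u=0. \]
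The positive periodic function $r+|\tau|/(4r)$ is an eigenfunction of
$\partial_t^2+2r^2+\tau^2/(8r^2)$ with eigenvalue $\max\{1,1-\tau\}$. For
$\tau\in I$ this number is less than $4$. Hence the Fourier modes
$e^{ij\theta}$ with $|j|\ge2$ have an exponential dichotomy. The modes
$j=0,\pm1$ contain the six \emph{geometric} Jacobi fields, obtained by
varying $(f,q)$. Those coming from $f$ grow linearly, since $P'\ne0$. The
bounded ones are the translations $c\cdot\nu$, where $c\in\R^3$ and $\nu$ is
the unit normal.

Except in Section 3, we use coordinates $(s,\theta)$, where $s$ is the
multiple of $t$ for which the necks lie at the integers.

\subsection{Weights}

To each closed curve on an immersed surface with $H=1$ one associates a force
and a torque, which depend only on the homology class of the curve
\cite{KKS}. We normalize them so that, for a cross-section of $D(f,q)$, they
equal $f$ and $q\times f$. This gives \eqref{bal}. For a surface with compact
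boundary, the forces and torques of the boundary curves must be added to the
sums in \eqref{bal}.

\begin{definition}\label{adm}
A triple $(\tau_1,\tau_2,\tau_3)\in I^3$ is \emph{admissible} if the numbers
$|\tau_j|$ satisfy the strict triangle inequalities and if, for every
$t\in(0,1]$, the numbers $|\rho(t\tau_j)|$ satisfy the strict triangle
inequalities and have sum less than $1$.
\end{definition}

\begin{definition}
A \emph{block} is a CMC surface of genus zero with three ends, exponentially
asymptotic to Delaunay ends with weights in $I$, on which every bounded
Jacobi field is a translation $c\cdot\nu$.
\end{definition}

The weight vectors of a block form a triangle. Hence a rotation takes them to
any three vectors that have sum zero and the same lengths.

\subsection{Known results}

Let $C^{l,1/2}_\delta$ denote the H\"older space of functions that are
$O(e^{-\delta s})$ on the ends. The first result is proved in \cite{KMP} for
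unduloid ends. It uses only the properties of Jacobi fields listed in
Subsection 2.1; see \cite[\S3]{JlPa} for nodoid ends.

\begin{theorem}\label{lin}
Let $\Sigma$ be a CMC surface of finite topology with $n$ ends, exponentially
asymptotic to Delaunay ends with weights in $I$. Let $W$ be spanned by the
$6n$ geometric Jacobi fields, cut off to the ends. For small $\delta>0$, the
Jacobi operator $C^{2,1/2}_\delta\oplus W\to C^{0,1/2}_\delta$ is Fredholm
of index $3n$, and its kernel consists of all Jacobi fields of polynomial
growth. It is surjective if $\Sigma$ has no nonzero exponentially decaying
Jacobi field.
\end{theorem}

\begin{theorem}\label{triund}
{\rm \cite{GKS1}, \cite{KKR}, \cite{GKKRS}}
Every admissible triple of positive weights belongs to a triunduloid. This
surface has no nonzero $L^2$ Jacobi field, and the three weights are local
coordinates on the moduli space of triunduloids modulo rigid motions.
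\end{theorem}

In \cite{GKKRS} the moduli space is identified diffeomorphically with the
space of triples of points in $S^2$, whose mutual distances are the necksizes
$2\pi\rho(\tau_j)$. For a nondegenerate spherical triangle these distances
are coordinates, which gives the form stated above. A bounded Jacobi field
does not change the weight vectors to first order. By Theorem \ref{triund} it
therefore comes from a rigid motion, and that motion must be a translation.
So these triunduloids are blocks.

A conformal CMC immersion with Hopf differential $Q$ has an associated
holomorphic family of flat $SL_2(\C)$-connections $\nabla^\lambda$,
$\lambda\in\C^*$, which are unitary for $|\lambda|=1$. The adjoint connection
of $\nabla^\lambda$ is given by the Gauss--Weingarten equations, with
$(Q,\bar Q)$ replaced by $(\lambda Q,\lambda^{-1}\bar Q)$.

\begin{theorem}\label{trin}
{\rm \cite[Theorem 10.5]{SKKR}, \cite{KRS}; see also \cite{Sch}.}
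For every admissible triple there is a conformal CMC immersion of the
thrice-punctured sphere with the following properties:
\begin{enumerate}
\item[1)] The $j$-th end converges smoothly to a Delaunay end of weight
$\tau_j$.
\item[2)] For all $\lambda$ on one side of the unit circle, $\nabla^\lambda$
is gauge equivalent to the hypergeometric equation whose exponents at the
$j$-th puncture are $(1\pm\alpha_j)/2$, where
\[ \alpha_j^2=1+\tau_j\,\frac{(\lambda-1)^2}{4\lambda}. \]
\end{enumerate}
\end{theorem}

Property 2) is how the surface is constructed. The hypergeometric equation is
its holomorphic potential, and the gauge is the positive factor in the
Iwasawa decomposition. Which side of the circle occurs is a matter of
convention.

\subsection{Lemmas}

The first lemma is known for unduloids \cite{KKS}. We include the usual
argument, since we need it for nodoids.

\begin{lemma}\label{decay}
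A CMC end that converges smoothly to a Delaunay end $D$ with weight in $I$
converges to it exponentially.
\end{lemma}

\begin{proof}
The six geometric Jacobi fields realize all Cauchy data in the modes
$0,\pm1$. So for large $s$ there is a unique Delaunay surface $D_s$, locally
close to $D$, over which the end is a graph whose Cauchy data in these modes
vanish at $s$. Let $b(s)$ be the supremum of the absolute value of this graph
function on $[s-1,s+1]$. We claim that, if $T$ is a large constant, then
\[ b(s)\le\tfrac12\sup_{|s'-s|\le T}b(s')\qquad\text{for all large }s. \]
Suppose that this fails along $s_n\to\infty$. Comparing overlapping
intervals, we see that for $|s'-s_n|\le T$ the surfaces $D_{s'}$ and
$D_{s_n}$ locally differ by $O(b(s_n))$. Hence the graph functions over
$D_{s_n}$, divided by $b(s_n)$, subconverge to a Jacobi field on an interval
of length $2T+2$. This field has no modes $0,\pm1$. Its supremum is $1$ on
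the central interval of length $2$, and at most $2$ on the whole interval.
For large $T$ this contradicts the exponential dichotomy.

The claim shows that $b$ decays exponentially. Hence the $D_s$ converge
exponentially fast, and their limit is $D$.
\end{proof}

The next lemma says that a thin tube can be split off from a thick one,
provided that it is nearly perpendicular to it.

\begin{lemma}\label{peel}
The following triples are admissible for all large $N$.
\begin{enumerate}
\item[1)] The side lengths of a fixed nondegenerate triangle, divided by $N$,
with any signs.
\item[2)] The triples with absolute values $i|f|/N$, $|g|/N$,
$|\pm if+g|/N$, for all $1\le i\le N$. Here $f$ is a weight vector of weight
$\tau\in I$, the first and third entries have the sign of $\tau$, the second
is positive, and $g\neq0$ is a fixed vector with
\begin{equation}\label{angle}
|\cos\angle(f,g)|<\min\{1,\sqrt{1-\tau}\,\}.
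\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\rho_t(x)=\rho(tx)/t$ is smooth for $t\in[0,1]$ and $x<1$. It
satisfies $\rho_t(0)=0$ and $\rho_t'(x)=1/(4\sqrt{1-tx})$. In case 1) the
numbers $4N|\rho_t(\tau_j)|$ converge to the given side lengths, uniformly in
$t$. This proves 1).

In case 2) the vectors $f$ and $g$ are not parallel, so the $|\tau_j|$
satisfy the strict triangle inequalities. Suppose that admissibility fails
along a sequence $N\to\infty$. By 1) we may assume that $i\to\infty$. Then,
uniformly in $t$,
\[
N|\rho_t(\tau_1)|\to\infty,\qquad N\rho_t(\tau_2)\to|g|/4,\qquad
N|\tau_3-\tau_1|\to|g|\,|\cos\angle(f,g)| .
\]
By \eqref{angle} and the mean value theorem,
$\limsup N|\rho_t(\tau_3)-\rho_t(\tau_1)|<|g|/4$. So the triangle
inequalities hold. Moreover
$\sum_j|\rho(t\tau_j)|\le2|\rho(\tau)|+o(1)<1$. This is a contradiction.
\end{proof}

A \emph{tree of triangles} is a finite trivalent tree in which each vertex
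carries three noncollinear vectors with sum zero, one for each incident edge.
The two vectors on an interior edge must be opposite. The remaining vectors
are called the \emph{leaves}.

\begin{lemma}\label{tree}
Let $g_1,\dots,g_p$ be nonzero vectors with sum zero, not all parallel. For
every $N$ there is a tree of triangles whose leaves are $N$ copies of each
$g_i$. The triangles can be taken from a finite set independent of $N$.
\end{lemma}

\begin{proof}
We first treat $N=1$, by induction on $p$. The case $p=3$ is clear. Let
$p\ge4$. Every line through the origin misses at least two of the vectors,
because their sum is zero. Hence there are two disjoint pairs of nonparallel
vectors. Replace one pair by its sum. The new family is still noncollinear,
so the induction applies.

Now take such a tree for the family $(-g_1,g_1,g_1,g_2,\dots,g_p)$. Attaching
it by its leaf $-g_1$ to a leaf $g_1$ of another tree adds one copy of each
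$g_i$ to the leaves of that tree. Do this $N-1$ times.
\end{proof}

\section{The previously known trinoids}

In this section we prove Theorem \ref{nondeg}. The exceptional triples are
those which, after a permutation of the indices, satisfy
\begin{equation}\label{conic}
\bigl((m^2-1)(\tau_2-\tau_3)+l^2\tau_1\bigr)^2
=4l^2\tau_1\bigl(\tau_1+(m^2-1)\tau_2\bigr)
\end{equation}
for some integers $m\ge2$ and $l$. Each such equation defines a conic in the
projective plane, which meets the line $\tau_1=0$ in only one point.

Let $X:\Sigma\to\R^3$ be the trinoid of Theorem \ref{trin}, for an admissible
triple that is not exceptional.

\begin{lemma}\label{noinv}
If $\lambda\in\C^*\setminus\{1\}$, then the adjoint connection of
$\nabla^\lambda$ has no nonzero parallel section on $\Sigma$.
\end{lemma}

\begin{proof}
Suppose first that $|\lambda|=1$, and put $t=|\lambda-1|^2/4\in(0,1]$. The
monodromy is generated by three elements of $SU(2)$ whose product is the
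identity. By Theorem \ref{trin} and continuity of traces, their eigenvalues
are $\exp(\pm2\pi i\rho(t\tau_j))$. If there were a parallel section, the
three elements would lie in one circle subgroup. Then
$\rho(t\tau_1)\pm\rho(t\tau_2)\pm\rho(t\tau_3)$ would be an integer for some
choice of signs, contrary to admissibility.

Now let $|\lambda|\ne1$. Complex conjugation exchanges the parallel sections
for $\lambda$ and $1/\bar\lambda$. So we may assume that $\lambda$ is as in
Theorem \ref{trin}, 2). A parallel section is then a nonzero single-valued
quadratic expression $Z$ in the solutions of the hypergeometric equation.
These solutions are $(-1/2)$-forms, so $Z$ is a meromorphic vector field on
the sphere, holomorphic on $\Sigma$. Its order at the $j$-th puncture is $1$
or $1\pm\alpha_j$.

A nonzero holomorphic vector field on the sphere cannot vanish at three
points. So at some puncture, say the first, $Z$ has order $1-m$, where
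$m=\pm\alpha_1$ is a positive integer. Since $\lambda\ne1$, we have $m\ge2$.
The local monodromy there is $\pm\mathrm{Id}$. Indeed, otherwise the only
invariant quadratic expression, up to a factor, would be the square of the
solution with the larger exponent, and that has order $1+m$.

It follows that the other two local monodromies are inverse to each other up
to sign. Thus $l=\alpha_2\pm\alpha_3$ is an integer. Put
$\Lambda=(\lambda-1)^2/(4\lambda)$. We have
\[
m^2=1+\Lambda\tau_1,\qquad \alpha_2^2=1+\Lambda\tau_2,\qquad
(\alpha_2-l)^2=1+\Lambda\tau_3 .
\]
Eliminating $\alpha_2$ and $\Lambda$ gives \eqref{conic}, a contradiction.
\end{proof}

The following argument adapts the recursion for Jacobi fields that Pinkall
and Sterling used on tori \cite{PiSt}. It works on a trinoid because the
obstruction to the recursion is a quadratic differential with at most three
simple poles.

\begin{proof}[Proof of Theorem \ref{nondeg}]
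Write the metric as $e^{2\omega}|dz|^2$, with
$X_{z\bar z}=\frac12e^{2\omega}\nu$ and $Q=X_{zz}\cdot\nu$. Then $Q$ is
holomorphic, and the Gauss and Jacobi equations are
\[
\omega_{z\bar z}=-\tfrac14e^{2\omega}+|Q|^2e^{-2\omega},\qquad
u_{z\bar z}+\bigl(\tfrac12e^{2\omega}+2|Q|^2e^{-2\omega}\bigr)u=0 .
\]
The section $u\nu+\lambda^{-1}VX_z+wX_{\bar z}$ is parallel for the adjoint
connection of $\nabla^\lambda$ if and only if
\begin{align}
V_{\bar z}&=2\bar Qe^{-2\omega}u, &
u_z&=-QV-\tfrac12e^{2\omega}w, &
w_{\bar z}+2\omega_{\bar z}w&=u, \label{A}\\
w_z&=2Qe^{-2\omega}U, &
U_{\bar z}&=-\bar Qw-\tfrac12e^{2\omega}V, &
V_z+2\omega_zV&=U, \label{B}
\end{align}
with $U=\lambda u$. For $\lambda=1$ the solutions are the constant vectors
in $\C^3$.

Let $\mathcal B$ be the space of bounded complex-valued Jacobi fields, and
let $\mathcal T\subset\mathcal B$ be the space of translations $c\cdot\nu$,
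$c\in\C^3$. By Lemma \ref{decay} and Theorem \ref{lin}, $\mathcal B$ is
finite-dimensional. On each end we use a conformal cylindrical coordinate
$z=t+i\theta$, in which $X$ converges exponentially to the Delaunay end.
Boundedness of tensors refers to this coordinate.

\medskip\noindent
{\sf Claim.} For each $u\in\mathcal B$ there is a unique bounded solution
$(V,w,U)$ of \eqref{A} and \eqref{B}. The function $U$ lies in $\mathcal B$,
and on the $j$-th end
\begin{equation}\label{shift}
U-u=\kappa_j\,d_j\cdot\nu+o(1)
\end{equation}
for some $\kappa_j\in\C$, where $d_j$ is the direction of the end.
\medskip

By Theorem \ref{lin}, $u=c_j\cdot\nu+O(e^{-\delta t})$ on the $j$-th end.
The constant vector $c_j$ provides a bounded solution of the first equation
of \eqref{A} for $c_j\cdot\nu$. Subtract these solutions, cut off to the
ends. There remains a $\bar\partial$-equation for a vector field on the
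sphere, with a right side that is H\"older continuous and vanishes at the
punctures. It has a unique solution vanishing at the three punctures. In the
cylindrical coordinate this solution is a constant plus an exponentially
decaying term. This gives $V$, which is unique among bounded solutions.

Define $w$ by the second equation of \eqref{A}, and $U$ by the third equation
of \eqref{B}. The Jacobi equation gives the third equation of \eqref{A}, and
the Gauss equation gives the second equation of \eqref{B}. It follows that
\[
(e^{2\omega}w_z)_{\bar z}=e^{2\omega}(u_z-2\omega_{z\bar z}w)
=-e^{2\omega}QV-2|Q|^2w=2QU_{\bar z}.
\]
So the quadratic differential $\Psi=e^{2\omega}w_z-2QU$ is holomorphic.

Up to decaying terms, the pair $(u,V)$ on the $j$-th end is the sum of the
pair given by $c_j$ and a pair $(0,\mathrm{const})$. The first pair has
$U=u$ and $\Psi=0$. The second has $U=2\omega_zV$ and $\Psi=-2Q_zV$. On a
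Delaunay end $Q$ is constant and $2\omega_z=r_t/r=\pm d_j\cdot\nu$. This
proves \eqref{shift}, and shows that $\Psi\to0$ on each end. Hence $\Psi$ has
at most three simple poles on the sphere, so $\Psi=0$. This is the first
equation of \eqref{B}. Finally,
\[
U_{z\bar z}=-\bar Qw_z-\tfrac12e^{2\omega}U
=-\bigl(2|Q|^2e^{-2\omega}+\tfrac12e^{2\omega}\bigr)U ,
\]
so $U\in\mathcal B$. This proves the Claim.

Set $\mathcal Ru=U$. The linear map $\mathcal R:\mathcal B\to\mathcal B$ is
the identity on $\mathcal T$. Suppose that $\mathcal B\ne\mathcal T$. Then
$\mathcal R$ has an eigenvector on $\mathcal B/\mathcal T$. That is, there
are $u\notin\mathcal T$, $\lambda\in\C$ and $c\in\C^3$ with
$\mathcal Ru=\lambda u+c\cdot\nu$.

If $\lambda=1$, then \eqref{shift} gives $c=\kappa_jd_j$ for every $j$. The
$d_j$ are not all parallel, so $c=0$. Then $u$ comes from a constant vector,
contrary to $u\notin\mathcal T$.

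If $\lambda\ne1$, we add $(\lambda-1)^{-1}c\cdot\nu$ to $u$ and obtain
$U=\lambda u$. For $\lambda\ne0$ this contradicts Lemma \ref{noinv}. For
$\lambda=0$ we get $w_z=0$. Then $\bar w$ is a holomorphic vector field
vanishing at the three punctures, so $w=0$. Hence $u=0$ by \eqref{A}, again a
contradiction.
\end{proof}

In summary, an admissible triple is the triple of weights of a block if its
entries are all positive, or if it is not exceptional.

\section{Proof of the main result}

We now prove Theorem \ref{main}. The frame is chosen first, then the integer
$N$, and finally an integer $L$, which is the scale of the frame.

\subsection{Joining two ends}

Let $\Sigma$ be a block with asymptotic data $\zeta^0=(f_i^0,p_i^0)_{i=1,2,3}$.
For $\zeta$ near $\zeta^0$ choose immersions $Y_\zeta$, depending smoothly on
$\zeta$, which coincide with the Delaunay ends $D(f_i,p_i)$ for $s\ge s_0$.
We arrange that $\Sigma$ is a normal graph over $Y_{\zeta^0}$. The angular
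coordinate on an end is carried along by the shortest rotation that takes the
original direction to the new one. Fix $\delta>0$ small, and less than the
rate at which the ends converge.

For $u\in C^{2,1/2}_\delta$ let $G(\zeta,u)$ be the mean curvature, minus
$1$, of the normal graph of $u$ over $Y_\zeta$. On an end it equals
$h_\tau(u)$, where the operator $h_\tau$ has periodic coefficients depending
smoothly on the weight $\tau$, and $h_\tau(0)=0$. Thus $G$ is a smooth map
into $C^{0,1/2}_\delta$ near $\Sigma$. By Theorem \ref{lin} it is a
submersion, and its zero set has dimension $9$.

The functions $(f_1,f_2,p_1)$ are coordinates on this zero set. Indeed, a
tangent vector that fixes $f_1$ and $f_2$ also fixes $f_3$, by \eqref{bal}.
It is therefore a bounded Jacobi field, hence a translation, and it vanishes
if it fixes $p_1$. From now on we hold $p_1$ fixed, and translate blocks
afterwards when necessary. Then $G$ is still a submersion, and its zero set
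is parametrized by the balanced triples $(f_1,f_2,f_3)$.

Consider two ends, belonging to different blocks, with equal weights and
opposite directions. Let $u,u'$ be the graph functions on them, and let $m$
be a large integer. Identify the two cylinders by $s'=m-s$, with matching
angular coordinates. Choose cutoff functions with derivatives bounded
independently of $m$, such that
\[
\chi=\begin{cases}1,& s\le 3m/4,\\ 0,& s\ge7m/8,\end{cases}\qquad
\psi=\begin{cases}1,& s\le m/3,\\ 0,& s\ge2m/3,\end{cases}
\]
and put $\chi'(s)=\chi(m-s)$ and $\psi'=1-\psi$. With $\tau$ the weight of
the first end, define
\[ E=h_\tau(\chi u+\chi'u')-\chi h_\tau(u)-\chi'h_\tau(u'). \]
This function is supported in $m/8\le s\le7m/8$. To \emph{couple the two ends
at length $m$} means to add $\psi E$ to the map $G$ of the first block and
$\psi'E$ to that of the second. Several ends of a block may be coupled at the
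same time.

\begin{lemma}\label{join}
On bounded sets, the coupling terms and their first derivatives with respect
to $(\tau,u,u')$ are $O(e^{-\delta m/3})$ in $C^{0,1/2}_\delta$. Suppose that
the coupled equations hold, and that, after translating the blocks, the data
of the two ends satisfy
\begin{equation}\label{match}
f'=-f,\qquad p'=p+m\,\Pi(f).
\end{equation}
Then the graph of $\chi u+\chi'u'$ joins the two blocks and has mean
curvature $1$.
\end{lemma}

\begin{proof}
On the support of $\psi$ we have $\chi=1$. For $s\le m/4$ this gives
$E=O(|u'|)=O(e^{-\delta(m-s)})$. For $m/4\le s\le2m/3$ we also have
$\chi'=1$, so $E=O(|u|\,|u'|)=O(e^{-\delta m})$. Here $|\cdot|$ is the local
$C^{2,1/2}$ norm. After multiplication by $e^{\delta s}$, both bounds are
$O(e^{-\delta m/3})$. The derivatives, and the term $\psi'E$, are estimated
in the same way.

If \eqref{match} holds, the two ends run along the same Delaunay surface in
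opposite directions, and the identification of coordinates is the geometric
one. The equations say that $h_\tau(u)=-\psi E$ on the support of $\chi$ and
$h_\tau(u')=-\psi'E$ on the support of $\chi'$. Since $\chi\psi=\psi$ and
$\chi'\psi'=\psi'$, we get
$h_\tau(\chi u+\chi'u')=E-\psi E-\psi'E=0$.
\end{proof}

Suppose that blocks are placed at the vertices of a tree of triangles, with
the given weight vectors, and with equal weights at the two ends of each
interior edge. The equations $G=0$, together with $f'=-f$ on the interior
edges, define a submersion. Its zero set is parametrized by the weight
vectors of all the free ends but one. Now couple all the interior edges at
length $m$. By Lemma \ref{join} and the implicit function theorem, the same
statements hold for the coupled system when $m$ is large, in a neighborhood
of the given weight vectors.

Since the graph is a tree, the blocks can be translated one after another so
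that \eqref{match} holds. Each solution is therefore a connected CMC surface
of genus zero. In particular its ends satisfy \eqref{bal}. We fix one large
$m$, and call this family the \emph{node surface} of the tree.

\subsection{The frame}

Choose distinct points $x_1,\dots,x_k$ such that $x_j$ is an integer multiple
of $\Pi(f_j)$ and a positive multiple of $f_j$. Choose three more points
$x_A,x_B,x_C$ close to the origin and in general position, and put
$f_A=f_B=f_C=0$. These $k+3$ points are the \emph{nodes}. The \emph{bars} are
the three sides of the triangle $x_Ax_Bx_C$ and the segments from each $x_j$
to its three vertices. For a bar $\beta$ at a node $a$, let $\ell_\beta$ be
its length, and let $d_{a\beta}$ be the unit vector pointing from $x_a$ along
$\beta$. We may assume that:
\begin{enumerate}
\item[1)] no $x_j$ lies in the plane of the triangle;
\item[2)] no two bars at a node are parallel;
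\item[3)] $d_{j\beta}\cdot f_j<0$ for the three bars at $x_j$.
\end{enumerate}

By 1) the frame is infinitesimally rigid. That is, a displacement of the
nodes that preserves the lengths of the bars to first order is a rigid
motion. By duality, any load on the nodes with zero total force and torque
can be balanced by forces along the bars. The load $(f_a)$ is of this kind,
so there are numbers $\sigma_\beta$ with
\begin{equation}\label{stress}
f_a+\sum_{\beta\ni a}\sigma_\beta\,d_{a\beta}=0\qquad\text{for all }a.
\end{equation}
Write $\sigma_\beta=\tau_\beta^++\tau_\beta^-$, with $\tau_\beta^+>0$ and
$\tau_\beta^-<0$. There is one free parameter for each bar.

At each node choose a cyclic order $\beta\mapsto\beta'$ of its bars, in which
some three consecutive bars are linearly independent. Put
\[ g_{a\beta}=\tau^-_\beta\,d_{a\beta}+\tau^+_{\beta'}\,d_{a\beta'} . \]
These vectors are nonzero, and $\sum_\beta g_{a\beta}=-f_a$. They are not all
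parallel, since $g_{a\beta}$ and $g_{a\beta'}$ are independent whenever
$\beta,\beta',\beta''$ are. At the node $x_j$ call the three vectors
$g_{j1},g_{j2},g_{j3}$, and put
\[ g_j'=g_{j1},\qquad g_j''=g_{j2}+g_{j3}=-f_j-g_j' . \]
By 3) we can choose the free parameters so that $g'_j$ is perpendicular to
$f_j$ and as long as we like. Then both $g_j'$ and $g_j''$ satisfy
\eqref{angle} with $f=f_j$. We can do this for all $j$ at once, since
different nodes $x_j$ have no bar in common. Condition \eqref{angle} persists
on an open set of parameters.

Within this open set we choose the parameters so that none of the following
triples is exceptional:
\begin{enumerate}
\item[a)] $(\tau_\beta^-,\ \tau^+_{\beta'},\ |g_{a\beta}|)$, for all nodes
$a$ and bars $\beta\ni a$;
\item[b)] $(-i|f_j|,\ |g|,\ \pm|if_j\pm g|)$, for all $j$, all integers
$i\ge1$, all signs, and $g=g_j',g_j''$.
\end{enumerate}
To see that this is possible, it is enough to check that none of the
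countably many real-analytic conditions \eqref{conic} holds identically.

In case a), as $\tau_\beta^-$ varies, the triple moves along an arc of the
conic $\tau_3^2=\tau_1^2+\tau_2^2+2\gamma\tau_1\tau_2$, where
$\gamma=d_{a\beta}\cdot d_{a\beta'}\in(-1,1)$. This conic is irreducible, and
it meets each coordinate line in two distinct complex points. So it is not
one of the conics \eqref{conic}.

In case b), the vector $g$ ranges over an open subset of a plane on which
$g\cdot f_j$ is not constant. Hence the pair $(|g|^2,g\cdot f_j)$ covers an
open set, and so does the projective class of the triple.

\subsection{The node surfaces}

For each node $a$ and each large $N$ we construct a tree of blocks. The first
step is a tree whose free ends are $N$ unduloids with weight vector
$g_{a\beta}/N$ for each bar $\beta\ni a$, together with one end with weight
vector $f_j$ if $a=j$.

For $a=A,B,C$, take the tree of Lemma \ref{tree}, divide its vectors by $N$,
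and let all ends be unduloids.

For $a=j$, drop the index $j$ and consider the triangles
\[
\tfrac1N\bigl(if,\ g',\ -if-g'\bigr)\quad(1\le i\le N),\qquad
\tfrac1N\bigl(if+g',\ g'',\ -(i-1)f\bigr)\quad(2\le i\le N).
\]
They link up alternately into a chain, as $i$ decreases from $N$ to $1$. The
chain begins with the leaf $f$, and it terminates with the leaf
$-(f+g')/N=g''/N$. Its leaves other than $f$ are $N$ copies of $g'/N$ and $N$
copies of $g''/N$, and we let these be unduloids. All other ends in the chain
have the same type, unduloid or nodoid, as $D(f_j,q_j)$. To each leaf $g''/N$
attach the triangle $(-g'',g_{j2},g_{j3})/N$, with three unduloid ends.

The second step is the same at all nodes. To each leaf $g_{a\beta}/N$ attach
the triangle
\[
\tfrac1N\bigl(-g_{a\beta},\ \tau^-_\beta d_{a\beta},\
\tau^+_{\beta'}d_{a\beta'}\bigr),
\]
in which the second end is a nodoid and the other two are unduloids.

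By Lemma \ref{peel}, all of these triples are admissible when $N$ is large.
Those with a negative entry are multiples of the triples in a) and b). So
they all belong to blocks, and Subsection 4.1 gives a node surface
$\Sigma_a$.

For each bar $\beta\ni a$, the surface $\Sigma_a$ has $2N$ ends in the
direction $d_{a\beta}$. Half of them have weight $\tau_\beta^+/N$, and half
have weight $\tau_\beta^-/N$. The only other end is the \emph{outer} end of
$\Sigma_j$, with weight vector $f_j$. Let $p_j^0$ be the center of a neck of
its asymptote, namely the point $s=0$.

Along each bar, pair the ends of the two node surfaces so that paired ends
have equal weight. We call such a pair a \emph{tube}. Orient each tube $e$,
say from the node $a$ to the node $b$. Let $\tau_e$ be its weight, $\ell_e$
and $d_e$ the length and direction of its bar, and $P_e=P(\tau_e)$. Its two
ends have data $(\tau_ed_e,p_e^0)$ and $(-\tau_ed_e,p_{\bar e}^0)$. Put
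$o_e=p^0_{\bar e}-p^0_e$.

\subsection{The period problem}

Couple the two ends of each tube $e$ at an integer length
\[ m_e=L\ell_e/P_e+\mu_e , \]
where the real numbers $\mu_e$ are chosen below and stay bounded as
$L\to\infty$. By Lemma \ref{join}, the solutions of the coupled equations are
still parametrized by the weight vectors of all but one of the ends of each
$\Sigma_a$. The remaining weight vectors, and the points $p_e,p_{\bar e},p_j$,
are functions of these parameters, which the coupling changes by
$O(e^{-cL})$ in $C^1$.

Write the weight vector of each end as its original value plus $\varphi/L$,
and translate $\Sigma_a$ by $Lx_a+y_a$, with $y_A=0$. We must solve
\begin{gather}
\varphi_{\bar e}=-\varphi_e,\qquad \varphi_1=\dots=\varphi_{k-1}=0,
\label{P1}\\
(Lx_b+y_b+p_{\bar e})-(Lx_a+y_a+p_e)
=m_e\,\Pi(\tau_ed_e+\varphi_e/L). \label{P2}
\end{gather}
If there are $n$ tubes, there are $6n+3k-3$ equations, and the same number of
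unknowns. By Lemma \ref{join}, a solution gives a CMC surface whose ends are
the $k$ outer ends. For this surface, \eqref{bal} shows that $\varphi_k=0$ as
well.

The derivative of $\Pi$ is $P'$ in the direction $d$, and $P/\tau$ in the
perpendicular directions. So, on bounded sets of $(\varphi,y)$ and up to an
error that tends to zero in $C^1$ as $L\to\infty$, our system is the affine
system consisting of \eqref{P1} and
\begin{equation}\label{lim}
\varphi_e=K_e\bigl(y_b-y_a+o_e-\mu_eP_ed_e\bigr),\qquad
\sum_{\text{ends of }\Sigma_a}\varphi=0 .
\end{equation}
Here $K_e$ is the symmetric matrix with eigenvalue
\[ \kappa_e=\frac{P_e}{\ell_eP'(\tau_e)} \]
in the direction $d_e$, and eigenvalue $\tau_e/\ell_e$ on $d_e^\perp$.
Summing the second equation over $a$ gives $\varphi_k=0$. So \eqref{lim} is
the equilibrium condition for the displacements $y_a$ of an elastic frame.

In what follows, $c$ and $C$ denote positive constants that depend on the
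choices in Subsection 4.2, but not on $N$ or $L$. By \eqref{per},
\begin{equation}\label{kap}
cN^{-1/2}\le\kappa_e\le C .
\end{equation}
We assume for now that the $f_j$ are not all parallel.

\medskip\noindent
{\sf Step 1: The frame is stable.}
For a bar $\beta$ or a tube $e$ from $a$ to $b$, write $\Delta y=y_b-y_a$.
The linear part of \eqref{lim} is given by the quadratic form
\[
\mathcal E(y)=\sum_e K_e\Delta y\cdot\Delta y
=\sum_\beta\Bigl(\sum_{e\subset\beta}\kappa_e\Bigr)(d_\beta\cdot\Delta y)^2
+\sum_\beta\frac{\sigma_\beta}{\ell_\beta}\,|d_\beta\times\Delta y|^2 .
\]
The last sum does not depend on $N$. In the sum before it, the coefficients
are at least $c\sqrt N$, by \eqref{kap}. For a rotation $y_a=\xi\times x_a$
we have $d_\beta\cdot\Delta y=0$, and \eqref{stress} gives
\[
\mathcal E(y)=\sum_\beta\sigma_\beta\ell_\beta|\xi\times d_\beta|^2
=\sum_j(\xi\times x_j)\cdot(\xi\times f_j)\ge c|\xi|^2 .
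\]
The inequality holds because $x_j$ is a positive multiple of $f_j$, and the
$f_j$ are not all parallel.

Write a general displacement as $y_a=y'_a+\xi\times x_a+\mathrm{const}$,
with $y'$ in a fixed complement of the rigid motions. Infinitesimal rigidity
gives, for large $N$,
\begin{equation}\label{coer}
\mathcal E(y)\ge c\sqrt N|y'|^2+c|\xi|^2-C|y'|\,(|y'|+|\xi|)
\ge \tfrac c2\bigl(\sqrt N|y'|^2+|\xi|^2\bigr).
\end{equation}
Hence the linear part of the affine system is invertible. It does not depend
on $L$.

\medskip\noindent
{\sf Step 2: The desired position is an equilibrium for some real $\mu_e$.}
Put $y_j^*=q_j-p_j^0$ and $y^*_A=y^*_B=y^*_C=0$. Let
$z_e=y_b^*-y_a^*+o_e$. Apply \eqref{bal} to each surface $\Sigma_a+y_a^*$,
and add the results. This gives
\[ \sum_jq_j\times f_j-\sum_ez_e\times\tau_ed_e=0 . \]
The first sum vanishes by hypothesis. This is the only place where the torque
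condition is used. So the second sum vanishes too.

For $y=y^*$, the part of $\varphi_e$ perpendicular to $d_e$ is
$(\tau_e/\ell_e)z_e^\perp$. It acts at $x_a$, and its negative acts at $x_b$.
These forces have total force zero and total torque
$-\sum_e\tau_ed_e\times z_e=0$. Hence they can be balanced by forces along
the bars. The component of $\varphi_e$ along $d_e$ is
$\kappa_e(d_e\cdot z_e-\mu_eP_e)$, which takes any value as $\mu_e$ varies.
So there are real numbers $\mu_e^*$, independent of $L$, for which $y^*$
solves \eqref{lim}.

\medskip\noindent
{\sf Step 3: Rounding.}
The tubes of a bar form two bundles, each consisting of $N$ tubes with the
same $\kappa_e$ and $P_e$. Given $L$, choose the integers $m_e$ successively
within each bundle, so that
\[
|\mu_e-\mu_e^*|\le1\quad\text{for each tube},\qquad
\Bigl|\sum_{e\in\text{bundle}}(\mu_e-\mu_e^*)\Bigr|\le1
\quad\text{for each bundle}.
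\]
Let $y$ be the solution of \eqref{lim} for these $\mu_e$. Then $y-y^*$ is the
response of the frame to forces along the bars, which have size at most $C$
by \eqref{per} and \eqref{kap}. Such forces do no work on rigid motions.
Decomposing $y-y^*$ as in Step 1, we get $\mathcal E(y-y^*)\le C|y'|$. By
\eqref{coer}, $|y'|\le CN^{-1/2}$ and $|\xi|\le CN^{-1/4}$. Since
$y_A=y_A^*$, we conclude that
\[ |y-y^*|\le CN^{-1/4}. \]

\medskip\noindent
{\sf Step 4: Conclusion.}
Fix any large $N$ with $CN^{-1/4}<\varepsilon/2$. As $L\to\infty$, the
solution of the affine system stays bounded. By the inverse function theorem,
\eqref{P1} and \eqref{P2} have a solution that differs from it by $o(1)$.

The $j$-th end of the resulting CMC surface has weight vector $f_j$. Its
asymptote has a neck centered at $Lx_j+y_j+p_j$. Since $Lx_j$ is an integer
multiple of $\Pi(f_j)$, this asymptote is $D(f_j,q_j+v_j)$, where
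$v_j=y_j-y_j^*+o(1)$. So $|v_j|<\varepsilon$ for large $L$.

The surface is connected, and it is oriented by its mean curvature vector. It
consists of $k+3$ pieces of genus zero joined by $2N(3k+3)$ tubes. Hence its
genus is $6N(k+1)-k-2$.

\medskip\noindent
{\sf Step 5: Parallel weight vectors.}
Suppose that all the $f_j$ are parallel to a unit vector $\xi_0$. Then
\eqref{stress} shows that the rotation $y^0_a=\xi_0\times x_a$ lies in the
kernel of $\mathcal E$. The estimate \eqref{coer} still holds for
$\xi\perp\xi_0$. We therefore add the equation $\xi\cdot\xi_0=0$, where $\xi$
is the rotational part of $y-y^*$.

We also add one unknown $\eta\in\R$. Choose a tube $e_0$ that is not parallel
to $\xi_0$, put $n_0=\xi_0\times d_{e_0}$, and add $\eta n_0$ to the right
side of \eqref{P2} for $e=e_0$. In the affine system, the load created by
$\eta$ does work $\pm\eta\tau_{e_0}|n_0|^2$ on $y^0$. So the enlarged affine
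system is invertible. Its solution has $\eta=0$, because the forces in Step 3
do no work on $y^0$. Steps 2--4 now apply without change.

They produce a surface with $H=1$ that has the $k$ outer ends and two boundary
curves. These are a cross-section of the tube $e_0$ and its translate by
$\eta n_0$, with opposite orientations. The forces of the two curves cancel,
so again $\varphi_k=0$. The force of the cross-section is
$F=\tau_{e_0}d_{e_0}+o(1)$. The balance of torques reads
\[ \sum_j(q_j+v_j)\times f_j\pm\eta\,n_0\times F=0 . \]
Take the component along $\xi_0$. The sum contributes nothing, and
$\xi_0\cdot(n_0\times F)=-\tau_{e_0}|n_0|^2+o(1)\ne0$. Hence $\eta=0$, and
the surface closes up. This completes the proof of Theorem \ref{main}. \qed

\section{Open problems}

Theorem \ref{main} leaves the following questions unanswered:
\begin{enumerate}
\item[1)] How small can the genus be in Theorem \ref{kus}? Our $N$ depends on
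the weight vectors. Is there a bound that depends only on $k$?
\item[2)] Which balanced configurations are realized by Alexandrov embedded
surfaces? There are then no struts, and we expect further obstructions.
\item[3)] What happens for cylindrical ends, and for nodoids of weight at
most $-3$? Cylindrical ends can be approximated, by applying Theorem
\ref{main} after multiplying all weights by a factor slightly less than $1$.
\item[4)] Is every trinoid of Theorem \ref{trin} a block, including those on
the conics \eqref{conic}?
\end{enumerate}

Our construction relies on long tubes, which have no counterpart among
minimal surfaces of finite total curvature. Even so, it suggests that
balancing is the essential condition there too.

\begin{conjecture}
Every balanced configuration of nonzero vectors, not all parallel, is
realized by complete immersed minimal surfaces with catenoid ends and of
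arbitrarily large genus.
\end{conjecture}

\begin{thebibliography}{GKKRS}

\bibitem[BrKa]{BrKa} {\sc C. Breiner and N. Kapouleas}, Embedded constant
mean curvature surfaces in Euclidean three-space, Math. Ann. 360 (2014),
1041--1108.

\bibitem[CoRo]{CoRo} {\sc C. Cos\'{\i}n and A. Ros}, A Plateau problem at
infinity for properly immersed minimal surfaces with finite total curvature,
Indiana Univ. Math. J. 50 (2001), 847--879.

\bibitem[CoWh]{CoWh} {\sc R. Connelly and W. Whiteley}, Second-order rigidity
and prestress stability for tensegrity frameworks, SIAM J. Discrete Math. 9
(1996), 453--491.

\bibitem[GKKRS]{GKKRS} {\sc K. Gro{\ss}e-Brauckmann, N. Korevaar, R. Kusner,
J. Ratzkin, and J. Sullivan}, Coplanar $k$-unduloids are nondegenerate, Int.
Math. Res. Not. (2009), 3391--3416.

\bibitem[GKS1]{GKS1} {\sc K. Gro{\ss}e-Brauckmann, R. Kusner, and J.
Sullivan}, Triunduloids: embedded constant mean curvature surfaces with three
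ends and genus zero, J. Reine Angew. Math. 564 (2003), 35--61.

\bibitem[GKS2]{GKS2} {\sc K. Gro{\ss}e-Brauckmann, R. Kusner, and J.
Sullivan}, Coplanar constant mean curvature surfaces, Comm. Anal. Geom. 15
(2007), 985--1023.

\bibitem[JlPa]{JlPa} {\sc M. Jleli and F. Pacard}, An end-to-end construction
for compact constant mean curvature surfaces, Pacific J. Math. 221 (2005),
81--108.

\bibitem[Kap]{Kap} {\sc N. Kapouleas}, Complete constant mean curvature
surfaces in Euclidean three-space, Ann. of Math. 131 (1990), 239--330.

\bibitem[KKR]{KKR} {\sc N. Korevaar, R. Kusner, and J. Ratzkin}, On the
nondegeneracy of constant mean curvature surfaces, Geom. Funct. Anal. 16
(2006), 891--923.

\bibitem[KKS]{KKS} {\sc N. Korevaar, R. Kusner, and B. Solomon}, The
structure of complete embedded surfaces with constant mean curvature, J.
Differential Geom. 30 (1989), 465--503.

\bibitem[KMP]{KMP} {\sc R. Kusner, R. Mazzeo, and D. Pollack}, The moduli
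space of complete embedded constant mean curvature surfaces, Geom. Funct.
Anal. 6 (1996), 120--137.

\bibitem[KRS]{KRS} {\sc M. Kilian, W. Rossman, and N. Schmitt}, Delaunay ends
of constant mean curvature surfaces, Compos. Math. 144 (2008), 186--220.

\bibitem[KUY]{KUY} {\sc S. Kato, M. Umehara, and K. Yamada}, General
existence of minimal surfaces of genus zero with catenoidal ends and
prescribed flux, Comm. Anal. Geom. 8 (2000), 83--114.

\bibitem[MaPa1]{MaPa1} {\sc R. Mazzeo and F. Pacard}, Constant mean curvature
surfaces with Delaunay ends, Comm. Anal. Geom. 9 (2001), 169--237.

\bibitem[MaPa2]{MaPa2} {\sc R. Mazzeo and F. Pacard}, Bifurcating nodoids,
Contemp. Math. 314 (2002), 169--186.

\bibitem[Maz]{Maz} {\sc L. Mazet}, The Plateau problem at infinity for
horizontal ends and genus 1, Indiana Univ. Math. J. 55 (2006), 15--64.

\bibitem[PaRo]{PaRo} {\sc F. Pacard and H. Rosenberg}, Attaching handles to
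Delaunay nodoids, Pacific J. Math. 266 (2013), 129--183.

\bibitem[PiSt]{PiSt} {\sc U. Pinkall and I. Sterling}, On the classification
of constant mean curvature tori, Ann. of Math. 130 (1989), 407--451.

\bibitem[Rat]{Rat} {\sc J. Ratzkin}, An end-to-end gluing construction for
surfaces of constant mean curvature, Ph.D. thesis, Univ. of Washington, 2001.

\bibitem[Ro1]{Ro1} {\sc W. Rossman}, Minimal surfaces in $\R^3$ with dihedral
symmetry, T\^ohoku Math. J. 47 (1995), 31--54; arXiv:0804.4205.

\bibitem[Ro2]{Ro2} {\sc W. Rossman}, The first bifurcation point for Delaunay
nodoids, Experiment. Math. 14 (2005), 331--342.

\bibitem[Sch]{Sch} {\sc N. Schmitt}, Constant mean curvature trinoids,
arXiv:math/0403036.

\bibitem[SKKR]{SKKR} {\sc N. Schmitt, M. Kilian, S.-P. Kobayashi, and W.
Rossman}, Unitarization of monodromy representations and constant mean
curvature trinoids in 3-dimensional space forms, J. London Math. Soc. 75
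(2007), 563--581.

\bibitem[Tra]{Tra} {\sc M. Traizet}, Construction of constant mean curvature
$n$-noids using the DPW method, J. Reine Angew. Math. 763 (2020), 223--249.

\end{thebibliography}
\end{document}
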